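\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\so}{\mathfrak{so}}\newcommand{\su}{\mathfrak{su}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SU}{SU}
\numberwithin{equation}{section}
\title{Holonomy and Ergodicity of Frame Flows below Quarter Pinching}
\author{Claude}
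\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Brin conjectured that the frame flow of a closed negatively curved $n$-manifold is ergodic, and even Bernoulli, as soon as the holonomy group is $\SO(n)$. We prove this for pointwise $\delta$-pinched metrics with $\delta>2/11$ if $n\neq7,8$, and with $\delta>2/9$ if $n=7,8$. This extends the theorem of Zhang and Zhang, which requires global pinching with $\delta>1/4$, to a range containing all rank-one locally symmetric metrics in its interior. We also give a sharp criterion for ergodicity in terms of the Weyl tensor which involves no pinching.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(M^n,g)$ is a smooth, closed, connected, oriented Riemannian manifold of negative sectional curvature, and $n\geq4$. Let $\pi:SM\to M$ be the unit tangent bundle and $FM$ the bundle of oriented orthonormal frames. The \emph{frame flow} carries a frame $(e_1,\ldots,e_n)$ by parallel transport along the geodesic with initial velocity $e_1$. It is an $\SO(n-1)$-extension of the geodesic flow, and its ergodic properties are understood with respect to the natural smooth measure on $FM$.

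For a constant $\delta\in(0,1]$, we call $g$ \emph{pointwise $\delta$-pinched} if
$$
 -\kappa(x)\leq\sec_g\leq-\delta\kappa(x)\qquad\text{on }T_xM
$$
for some positive function $\kappa$, and \emph{globally $\delta$-pinched} if $\kappa$ can be taken constant.

A reduction of the holonomy group produces first integrals of the frame flow. Brin proposed that nothing else does \cite[Conjecture~2.9]{Brin82}.

\begin{conjecture}[Brin]\label{conj}
If the holonomy group of $g$ is $\SO(n)$, then the frame flow is ergodic and Bernoulli.
\end{conjecture}

For odd $n\neq7$, ergodicity is a theorem of Brin and Gromov \cite{BG80}. In the other dimensions it holds for generic metrics \cite{Brin82}, and it was proved under global pinching close to $1$ in \cite{BK84,BP03}. Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS24} lowered the required constants to values between $0.27$ and $0.63$, depending on $n$. Zhang and Zhang \cite{ZZ26} then reached every $\delta>1/4$ in all dimensions, which settles the ergodicity part of Brin's pinching conjecture \cite[Conjecture~2.6]{Brin82}.

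All these pinching hypotheses force the holonomy group to be $\SO(n)$, and the recent proofs show that certain invariant tensors over $SM$ do not exist. At $\delta=1/4$ such tensors do exist, on complex, quaternionic and octonionic hyperbolic manifolds. To go further one has to prove that they come from parallel tensors on $M$. We do so in the following range.

\begin{theorem}\label{thm:main}
Let $g$ be pointwise $\delta$-pinched, where
$$
 \delta>\tfrac2{11}\quad\text{if }n\neq7,8,\qquad\qquad
 \delta>\tfrac29\quad\text{if }n=7,8.
$$
Then the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The frame flow is ergodic.
\item The frame flow is Bernoulli.
\item The holonomy group of $g$ is $\SO(n)$.
\item The universal cover is not K\"ahler, not quaternion-K\"ahler of dimension at least $8$, and not a Cayley hyperbolic plane.
\end{enumerate}
\end{theorem}

The new implication is (c)$\Rightarrow$(a); the others follow from known results. The theorem covers a $C^2$-neighbourhood of every negatively curved locally symmetric metric. It also decides the borderline case of \cite{ZZ26}.

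\begin{corollary}\label{cor:quarter}
Let $g$ be pointwise $\frac14$-pinched. Then the frame flow is Bernoulli unless $g$ is locally symmetric of nonconstant curvature.
\end{corollary}

Much of the argument depends only on the number
$$
 \theta=\theta(g)=\max_{(e_1,\ldots,e_n)\in FM}
 \frac{|\la R(e_1,e_2)e_3,e_4\ra|}{|\sec_g(e_1,e_2)|}.
$$
The numerator is a component of the Weyl tensor, so a bound on $\theta$ does not compare the curvatures of different planes.

\begin{theorem}\label{thm:weyl}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\theta(g)<1$, then the frame flow is Bernoulli. This applies to every locally conformally flat metric of negative curvature.
\item If $n=4$ or $n\equiv2\pmod4$, and $\theta(g)<3$, then conditions \textup{(a)--(d)} are equivalent.
\end{enumerate}
\end{theorem}

Complex hyperbolic metrics have $\theta=1$, so the constant in (i) is optimal. No optimality is claimed for $2/11$ and $2/9$, and we do not prove Conjecture~\ref{conj} without a curvature hypothesis.

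\medskip
\noindent\textbf{The strategy of the proof.}
By \cite{CLMS24}, non-ergodicity yields a flow-invariant tensor over $SM$ which is polynomial on the fibres. In \cite{CLMS24,ZZ26} its degree is bounded by integral estimates based on the Pestov identity. We use a maximum principle instead. The top Fourier mode of the tensor along great circles gives a highest weight function on $FM$ which satisfies a Cauchy--Riemann equation. At a maximum of its modulus, the degree is bounded by a multiple of $\theta$. The splitting of the geodesic vector field used here is that of Guillemin and Kazhdan for surfaces \cite{GK80}, and the argument is analogous to Bochner-type vanishing theorems for holomorphic sections \cite{KW70}.

Together with some results of \cite{ZZ26}, the bound leaves three structures, each of which occurs on a symmetric space. A linear unit vector field is known to define a K\"ahler structure. For a quadratic projector, we prove that it either describes a fibration by great spheres or contains a configuration incompatible with $\delta>4/25$; in the first case we show that it is parallel. For a linear unit spinor in dimension $8$, we use triality to show that negative curvature alone makes it parallel.

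Besides the formulation of the geometric reduction, we take three things from the preprint \cite{ZZ26}: the exclusion of quartic projectors, the spinorial description of the exceptional structures, and two inequalities for monogenic spinors. They are stated as Proposition~\ref{prop:parity}, Proposition~\ref{prop:spinor} and Lemma~\ref{lem:ZZ}.

\medskip
\noindent\textbf{Organisation of the article.}
Section~\ref{sec:max} contains the geometric reduction, the maximum principle and the degree bounds. Vector fields and projectors are treated in Section~\ref{sec:proj}, and dimensions $7$ and $8$ in Section~\ref{sec:spin}. The results above are deduced in Section~\ref{sec:proof}.

\section{Geometric reduction and a maximum principle}\label{sec:max}

The aim of this section is to bound the degree of invariant tensors in terms of $\theta$. The basic tool is Theorem~\ref{thm:max}.

\subsection{Invariant structures}
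Let $N\to SM$ be the bundle with fibre $v^\perp$ at $v$, and let $X$ be covariant differentiation along the geodesic flow. A smooth section $f$ of a pulled-back tensor or spinor bundle is \emph{invariant} if $Xf=0$. It is \emph{even} or \emph{odd} according to its behaviour under $v\mapsto-v$. By \cite[Theorem~4.1]{GPSU16}, an invariant section is a finite sum of spherical harmonics in $v$. The highest order which occurs is its \emph{degree}.

The next statement combines \cite[Theorem~1.1]{BG80} and \cite[Theorem~3.8]{CLMS24} with the exclusion of an $E_7$-reduction in dimension $134$ by Mart\'inez-Sandoval \cite{MS26}; see \cite[Proposition~2.1 and Lemma~6.1]{ZZ26}.

\begin{proposition}\label{prop:red}
If the frame flow is not ergodic, then $n$ is even or $n=7$. Over a connected finite cover of $M$, the bundle $N$ then carries
\begin{enumerate}[label=\textup{(\roman*)}]
\item an odd invariant unit section, if $n=4$ or $n\equiv2\pmod4$;
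\item an even invariant orthogonal projector of rank $1\leq r<n/2$, if $4\mid n$ and $n\geq12$;
\item an odd invariant orthogonal almost complex structure, if $n=7$;
\item a projector as in \textup{(ii)} or an odd invariant $G_2$-structure compatible with the metric, if $n=8$.
\end{enumerate}
\end{proposition}

Projectors on $N$ are extended by zero on $\R v$.

\subsection{Curvature conventions}
Let $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$ and put
$$
 A(a,b,c,d)=\la R(a,b)c,d\ra,\qquad K(a,b)=A(a,b,a,b).
$$
Thus $K=-\sec_g>0$ on orthonormal pairs. For $V=T_xM$ we identify $\Lambda^2V$ with $\so(V)$ by $\la\xi,a\wedge b\ra=\la\xi a,b\ra$. Then $A$ is a symmetric operator on $\Lambda^2V$ with $A(a\wedge b)=R(a,b)$. We abbreviate $A[\xi]=\la A\xi,\xi\ra$, and use the Bianchi identity in the form
\begin{equation}\label{eq:bianchi}
 A(a,b,c,d)=A(a,c,b,d)-A(a,d,b,c).
\end{equation}
If $\delta\leq K\leq1$ at a point, then Berger's inequality \cite[Lemma~3.7]{BoK78} reads
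\begin{equation}\label{eq:berger}
 |A(a,b,c,d)|\leq\tfrac23(1-\delta)\qquad\text{for orthonormal }a,b,c,d.
\end{equation}
A pointwise $\delta$-pinched metric therefore has $\theta\leq2(1-\delta)/(3\delta)$. In particular,
\begin{equation}\label{eq:theta}
 \delta>\tfrac2{11}\ \Longrightarrow\ \theta<3,\qquad\qquad
 \delta>\tfrac29\ \Longrightarrow\ \theta<\tfrac73.
\end{equation}

\subsection{Highest weight functions}
Let $\mathcal F$ be $FM$ or its double cover defined by a spin structure. Let $(\epsilon_i)$ be the standard basis of $\R^n$. Write $X_w$ for the standard horizontal vector field on $\mathcal F$ associated with $w\in\R^n$, put $X_i=X_{\epsilon_i}$, and write $Y^*$ for the fundamental vector field of $Y\in\so(n)$. Both notations are extended complex linearly. The frame flow is generated by $X_1$. The structure equations are
\begin{equation}\label{eq:structure}
 [Y^*,Z^*]=[Y,Z]^*,\qquad[Y^*,X_w]=X_{Yw},\qquad[X_1,X_2]=-R(e_1,e_2)^*,
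\end{equation}
where $R(e_1,e_2)$ is expressed in the frame $(e_i)$ under consideration.

The elements $Y_j=\epsilon_{2j-1}\wedge\epsilon_{2j}$ span a Cartan subalgebra $\mathfrak t$. Put $\zeta=\epsilon_1-i\epsilon_2$, so that $Y_1\zeta=i\zeta$. For the usual ordering, the sum $\mathfrak n^+$ of the positive root spaces is spanned by the $\zeta\wedge\epsilon_c$, $c\geq3$, and the positive root vectors of $\so(n-2)$. A smooth function $\phi:\mathcal F\to\C$ has \emph{highest weight} $\Lambda=(\Lambda_j)$ if $Y_j^*\phi=i\Lambda_j\phi$ for all $j$ and $Y^*\phi=0$ for all $Y\in\mathfrak n^+$.

\begin{theorem}\label{thm:max}
If $\phi\not\equiv0$ has highest weight $\Lambda$ and $X_\zeta\phi=0$, then
$$
 \Lambda_1\leq\theta\sum_{j\geq2}|\Lambda_j|.
$$
\end{theorem}
\begin{proof}
Take a frame at which $|\phi|$ is maximal, and write $\phi=e^{\alpha+i\beta}$ near it, with $\alpha,\beta$ real. The equation $(X_1-iX_2)\phi=0$ says that $X_1\alpha=-X_2\beta$ and $X_2\alpha=X_1\beta$. At the maximum, \eqref{eq:structure} gives
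\begin{equation}\label{eq:maxineq}
 0\geq(X_1^2+X_2^2)\alpha=-[X_1,X_2]\beta=R(e_1,e_2)^*\beta.
\end{equation}
For every real $Y\perp\mathfrak t$ there is a real $Y'$ with $Y+iY'\in\mathfrak n^+$. Then $Y^*\beta=-Y'^*\alpha$, which vanishes at the maximum. So only the $\mathfrak t$-component of $R(e_1,e_2)$ contributes to \eqref{eq:maxineq}. Since $Y_j^*\beta=\Lambda_j$, we obtain
$$
 0\geq\Lambda_1K(e_1,e_2)+\sum_{j\geq2}\Lambda_jA(e_1,e_2,e_{2j-1},e_{2j}).
$$
Division by $K(e_1,e_2)>0$ finishes the proof.
\end{proof}

For $\Lambda=(k,0,\ldots,0)$ this recovers the vanishing of trace-free conformal Killing tensors in negative curvature \cite{DS11}.

\subsection{Degree bounds}

\begin{proposition}\label{prop:degree}
Let $u$ be an odd invariant section of $N$, and $P$ an even invariant section of $\Sym^2N$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\theta<3$, then $\deg u\leq1$ and $\deg P\leq4$.
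\item If $\theta<1$, then $u=0$ and $P$ is at each point a multiple of $\Id_N$.
\end{enumerate}
\end{proposition}
\begin{proof}
We treat the two sections in parallel, assuming them nonzero. Let $\mathcal I$ be the complex span of the functions $u_a=\la u(e_1),e_a\ra$, respectively $P_{ab}=\la P(e_1)e_a,e_b\ra$, on $FM$, where $a,b\geq2$. This space is stable under $\so(n-1)$ and annihilated by $X_1$. Each $f\in\mathcal I$ is a finite sum of \emph{modes} $f^{(j)}$, with $Y_1^*f^{(j)}=ijf^{(j)}$. The components are real, so the modes $j$ and $-j$ occur in them together. Let $k\geq0$ be the largest mode occurring in $\mathcal I$.

By \eqref{eq:structure}, $X_\zeta$ and $(\zeta\wedge\epsilon_c)^*$, $c\geq3$, raise modes by $1$, and their conjugates lower them by $1$. Let $f\in\mathcal I$. Taking the mode $k+1$ of $X_1f=0$ and of $(\epsilon_2\wedge\epsilon_c)^*f\in\mathcal I$, we find
\begin{equation}\label{eq:top}
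 X_\zeta f^{(k)}=0,\qquad(\zeta\wedge\epsilon_c)^*f^{(k)}=0.
\end{equation}

Let $\mathcal I_s\subset\mathcal I$ be spanned by the components with exactly $s$ indices different from $2$. As an $\so(n-2)$-module it is a quotient of $(\C^{n-2})^{\otimes s}$, and so is $\{f^{(k)}:f\in\mathcal I_s\}$. If the latter module is nonzero, choose a highest weight vector $\phi$ in it. By \eqref{eq:top}, Theorem~\ref{thm:max} applies to $\phi$, with $\Lambda_1=k$ and $\sum_{j\geq2}|\Lambda_j|\leq s$. Hence
\begin{equation}\label{eq:ks}
 k\leq s\theta\quad\text{whenever the mode $k$ occurs in }\mathcal I_s.
\end{equation}
Moreover, replacing $(e_1,e_2)$ by $(-e_1,-e_2)$ multiplies $\mathcal I_s$ by $(-1)^s$. All modes in $\mathcal I_s$ thus have the parity of $s$.

If $\theta<1$, these two facts force $k=0$, and then $\mathcal I_1=0$. So $u_3$, respectively $P_{23}$, vanishes in every frame. This proves (ii).

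Let $\theta<3$. For $u$ we get $k\leq1$, so $u_2$ has only the mode $0$. For $P$ we get $k\leq4$, and \eqref{eq:ks} excludes the mode $4$ from $\mathcal I_0$. Thus for $c,d\geq3$ the modes of $P_{22}$, $P_{2c}$, $P_{cd}$ are at most $2$, $3$, $4$, respectively. Put $v_t=\cos t\,e_1+\sin t\,e_2$ and expand in the frame $(v_t,\dot v_t,e_3,\ldots,e_n)$. It follows that $u(v_t)$ and $P(v_t)$ are trigonometric polynomials of degrees at most $1$ and $4$.

Finally, a nonzero harmonic polynomial of degree $m$ is not divisible by $\sum y_i^2$. It is therefore nonzero at some null vector $e_1-ie_2$, and its restriction to the corresponding great circle has degree exactly $m$. Applying this to the top harmonics of $u$ and $P$ proves (i).
\end{proof}

\section{Rigidity of invariant vector fields and projectors}\label{sec:proj}

We now show that the vector fields and projectors of Proposition~\ref{prop:red} come from parallel tensors. The main result is Theorem~\ref{thm:proj}.

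\subsection{Unit vector fields}

\begin{proposition}\label{prop:vector}
If $\theta<3$ and $N$ has an odd invariant unit section, then $g$ is K\"ahler.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:degree} the section is $v\mapsto Jv$, with $J$ a smooth field of endomorphisms. It is normal and of unit length, so $J$ is skew and orthogonal. Invariance says that $(\nabla_vJ)v=0$, that is, $J$ is a Killing $2$-form. On a closed negatively curved manifold every Killing $2$-form is parallel \cite[Proposition~4.2]{BMS20}.
\end{proof}

\subsection{Quadratic projectors}
The following is a consequence of the parity theorem of Zhang and Zhang. It is algebraic and assumes nothing about curvature.

\begin{proposition}[{\cite[Theorem~3.1 and Lemma~4.1]{ZZ26}}]\label{prop:parity}
A smooth even orthogonal projector on $N$ of degree at most $4$ is the restriction to $SM$ of a smooth field $Q$ of homogeneous quadratic maps $T_xM\to\Sym^2T_xM$.
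\end{proposition}

We first work in one tangent space $V$, where
\begin{equation}\label{eq:Q}
 Q(y)y=0,\qquad Q(y)^2=|y|^2Q(y).
\end{equation}
Such maps are Jacobi operators of Osserman curvature tensors with two eigenvalues (compare \cite{Nik03}), but we shall not need their classification. Put $Q_{xy}=Q(x+y)-Q(x)-Q(y)$. For a unit vector $v$, put
$$
 P_v=Q(v),\qquad E_v=\im P_v,\qquad L_v=\R v\oplus E_v,\qquad F_v=L_v^\perp,
$$
and let $r=\dim E_v$.

We collect the polarizations of \eqref{eq:Q}, several of which also appear in \cite[Section~3.2]{ZZ26}. The first equation gives
\begin{equation}\label{eq:cyclic}
 Q_{xy}z+Q_{yz}x+Q_{zx}y=0,\qquad Q_{xy}x=-Q(x)y.
\end{equation}
Hence $\la Q(x)y,y\ra=-\la Q_{xy}x,y\ra=\la Q(y)x,x\ra$, and by polarization
\begin{equation}\label{eq:pair}
 \la Q_{xy}z,w\ra=\la Q_{zw}x,y\ra.
\end{equation}
For orthonormal $v,w$ it follows that $w\in E_v$ if and only if $v\in E_w$, and that $w\in F_v$ if and only if $v\in F_w$. With $\{\,,\}$ denoting the anticommutator, the second equation gives, for orthonormal $v,x,y$,
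\begin{gather}
 \{P_v,Q_{vx}\}=Q_{vx},\qquad Q_{vx}^2=(P_v-P_x)^2,\label{eq:pencil}\\
 \{P_v,Q_{xy}\}+\{Q_{vx},Q_{vy}\}=Q_{xy}.\label{eq:three}
\end{gather}
In particular, $Q_{vx}$ maps $E_v$ into $E_v^\perp$ and $E_v^\perp$ into $E_v$. If $x,y$ lie both in $E_v$ or both in $F_v$, then $|Q_{xy}v|=|(P_x-P_y)v|=0$. By \eqref{eq:cyclic},
\begin{equation}\label{eq:skew}
 Q_{vx}y=-Q_{vy}x\qquad\text{for orthonormal $x,y$, both in $E_v$ or both in $F_v$}.
\end{equation}

Let $a\in E_v$ and $f\in F_v$ be unit vectors, and let $z=Q_{af}v$. We call $(v,z,a,f)$ an \emph{adapted quadruple}. Since $v\in E_a\cap F_f$, \eqref{eq:pencil} gives $|z|=|(P_a-P_f)v|=1$, $z\perp E_a$ and $z\in E_f$. Also $\la z,a\ra=-\la v,P_af\ra=0$ by \eqref{eq:cyclic}. Thus an adapted quadruple is orthonormal, and
\begin{equation}\label{eq:z}
 z\in F_a\cap E_f.
\end{equation}
By \eqref{eq:pair}, $z$ is the unique unit vector with $\la Q_{vz}a,f\ra=1$. Consequently $(a,f,v,z)$ is adapted too.

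For orthonormal $a,b\in E_v$, the identities above give
\begin{equation}\label{eq:t}
 Q_{vb}b=-v,\qquad Q_{vb}a\in F_v,\qquad|Q_{vb}a|^2=1-\la P_ba,a\ra.
\end{equation}
We say that $Q$ is \emph{of Hopf type} if $Q_{vb}a=0$ for all such $v,a,b$. In this case $L_b=L_v$ for every unit $b\in E_v$, by \eqref{eq:t}.

\begin{lemma}\label{lem:dichotomy}
If $Q$ is not of Hopf type, then $|Q_{vb}a|=1$ for some unit vector $v$ and some orthonormal $a,b\in E_v$.
\end{lemma}
\begin{proof}
Let $(v,a,b)$ maximize $t=|Q_{vb}a|$, and suppose that $0<t<1$. Write $Q_{vb}a=-Q_{va}b=tf$ with $f\in F_v$.

The vector $Q_{vb}f$ lies in $E_v\cap b^\perp$. It has length at most $t$ by maximality, and its inner product with $a$ is $t$. So $Q_{vb}f=ta$, and likewise $Q_{va}f=-tb$. By \eqref{eq:t}, $\{Q_{va},Q_{vb}\}f=-tv+tv=0$. Then \eqref{eq:three} gives
\begin{equation}\label{eq:Qabf}
 Q_{ab}f\in E_v.
\end{equation}
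Next, \eqref{eq:pencil} gives $t^2a=Q_{vb}^2a=a-P_vP_ba$. As $P_ba\perp v$, this means that
$$
 P_ba=(1-t^2)a+p,\qquad p\in F_v,\qquad|p|^2=t^2(1-t^2)>0.
$$

Let $w\in F_v$ be a unit vector. Move $v$ with velocity $w$, and move $a,b$ by parallel transport in the subbundle $E$, so that $\dot a=Q_{vw}a$ and $\dot b=Q_{vw}b$. The function $\la Q(b)a,a\ra$ is stationary by \eqref{eq:t}. Thus $\alpha+\alpha'=0$, where
$$
 \alpha=\la P_ba,Q_{vw}a\ra,\qquad\alpha'=\la P_ab,Q_{vw}b\ra.
$$
Apply \eqref{eq:three} to the triple $(b,v,w)$ and evaluate the resulting quadratic form at $a$. Since $\la Q_{vw}a,a\ra=0$, we get $\alpha=-t\la f,Q_{bw}a\ra$. In the same way $\alpha'=t\la f,Q_{aw}b\ra$. By \eqref{eq:cyclic} and \eqref{eq:Qabf},
$$
 \alpha-\alpha'=t\la f,Q_{ab}w\ra=0.
$$
Hence $0=\alpha=\la Q_{vw}a,p\ra=\la Q_{ap}v,w\ra$ for all $w\in F_v$. In the adapted quadruple $(v,c,a,p/|p|)$, the vector $c$ therefore belongs to $E_v$. But $c\perp a$ and $\la Q_{vc}a,p/|p|\ra=1>t$, contradicting maximality.
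\end{proof}

\subsection{Curvature inequalities}
From now on $Q$ is a smooth field satisfying \eqref{eq:Q}, of rank $1\leq r<n/2$, whose restriction to $SM$ is invariant. Invariance and its polarization read
\begin{equation}\label{eq:killing}
 (\nabla_vQ)(v)=0,\qquad(\nabla_vQ)_{vw}=-(\nabla_wQ)(v).
\end{equation}
The next lemma is modelled on Gray's curvature identity for nearly K\"ahler manifolds \cite{Gray70}.

\begin{lemma}\label{lem:gray}
Every adapted quadruple satisfies $K(v,z)\leq A(v,z,a,f)$.
\end{lemma}
\begin{proof}
Transport $v,a,f$ in parallel along the geodesic tangent to $v$. By invariance the conditions $a\in E_v$ and $f\in F_v$ persist, so $z=Q_{af}v$ keeps length $1$. Hence, by \eqref{eq:pair},
$$
 0\geq\la z'',z\ra=\la(\nabla^2_{v,v}Q)_{vz}a,f\ra.
$$
Differentiating \eqref{eq:killing} gives $(\nabla^2_{z,v}Q)(v)=0$ and $(\nabla^2_{v,v}Q)_{vz}=-(\nabla^2_{v,z}Q)(v)$. With $R=R(v,z)$, the Ricci identity yields
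$$
 (\nabla^2_{v,v}Q)_{vz}=-(R\cdot Q)(v)=Q_{v,Rv}-[R,P_v].
$$
Therefore $0\geq\la Rv,z\ra-\la Ra,f\ra$.
\end{proof}

\begin{lemma}\label{lem:pinch}
Suppose that $\delta\leq K\leq1$ at a point.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all unit vectors $v$ and $a\in E_v$ at that point, $K(v,a)\geq8\delta-1$.
\item If $\delta>4/25$, then $Q$ is of Hopf type at that point.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The space $E_v+E_a$ contains $v$ and $a$, and has dimension at most $2r<n$. Choose a unit vector $f$ orthogonal to it, and let $(v,z,a,f)$ be adapted. By \eqref{eq:pencil}, $Q_{va}f=0$. For unit $b\in E_v\cap a^\perp$, \eqref{eq:skew} then gives $\la z,b\ra=\la Q_{vb}a,f\ra=-\la b,Q_{va}f\ra=0$. Thus $z\in F_v$. By \eqref{eq:skew} again, $\la Q_{vf}a,z\ra=-1$, so $(v,-f,a,z)$ is adapted. Lemma~\ref{lem:gray} and \eqref{eq:bianchi} give
$$
 A(v,a,z,f)=A(v,z,a,f)-A(v,f,a,z)\geq K(v,z)+K(v,f)\geq2\delta.
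$$
Put $\xi=v\wedge z-a\wedge f$ and $\eta=v\wedge a-z\wedge f$. Lemma~\ref{lem:gray}, applied to $(v,z,a,f)$ and $(a,f,v,z)$, shows that $A[\xi]\leq0$. Since $\xi\pm\eta=(v\pm f)\wedge(z\pm a)$, we have $A[\xi\pm\eta]\geq4\delta$. Averaging over the two signs gives $A[\eta]\geq4\delta$. Therefore
$$
 K(v,a)+K(z,f)=A[\eta]+2A(v,a,z,f)\geq8\delta,
$$
and (i) follows from $K(z,f)\leq1$.

(ii) Otherwise Lemma~\ref{lem:dichotomy} provides orthonormal $a,b\in E_v$ such that $f=Q_{vb}a=-Q_{va}b$ is a unit vector of $F_v$. Both $(v,b,a,f)$ and $(v,a,b,-f)$ are adapted. By (i), Lemma~\ref{lem:gray}, \eqref{eq:bianchi} and \eqref{eq:berger},
$$
 2(8\delta-1)\leq A(v,b,a,f)-A(v,a,b,f)=A(v,f,a,b)\leq\tfrac23(1-\delta).
$$
This says that $\delta\leq4/25$.
\end{proof}

\subsection{Projectors of Hopf type}

\begin{lemma}\label{lem:hopf}
If $r\geq2$ and $Q$ is of Hopf type at every point, then $\nabla Q=0$.
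\end{lemma}
\begin{proof}
Write $D_x=\nabla_xQ$. Differentiating \eqref{eq:Q} shows that the symmetric operator $D_x(v)$ annihilates $v$, maps $E_v$ into $F_v$, and maps $F_v$ into $E_v$. So it vanishes as soon as it vanishes on $E_v$. Also $D_x$ has the symmetry \eqref{eq:pair}.

\smallskip
\noindent\emph{Step 1: $D_x(v)=0$ for $x\in L_v$.}
For all $a,b\in E_v$ we have $Q_{vb}a=-\la a,b\ra v$. Differentiate this along the geodesic tangent to $v$, with $a,b$ parallel. By \eqref{eq:killing}, $D_b(v)a=-(D_v)_{vb}a=0$. Together with $D_v(v)=0$, this proves the claim.

\smallskip
\noindent\emph{Step 2: $\la D_x(v)a,f\ra=0$ for unit $a\in E_v$, unit $f\in F_v$, and $x\in L_f$.}
Let $(v,z,a,f)$ be adapted. Since $|Q_{vz}f|=|P_zf|\leq1$ and $\la Q_{vz}f,a\ra=1$, we have $Q_{vz}f=a$. Move $v$ in its sphere with velocity $z$, and move $f$ so that it stays in $F_v$. Then $P_v\dot f=-Q_{vz}f=-a$. Differentiating $\la D_x(v)f,f\ra=0$ with $x$ fixed gives
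$$
 0=\la D_x(f)v,z\ra+\la D_x(v)f,\dot f\ra=\la D_x(f)v,z\ra-\la D_x(v)f,a\ra.
$$
The first term vanishes by Step 1.

\smallskip
\noindent\emph{Step 3: $D_x(v)=0$ for $x\in F_v$.}
For $a\in E_v$ and $f\in F_v$, put $J_af=Q_{af}v$. This vector lies in $F_v$, because $\la J_af,b\ra=\la Q_{vb}a,f\ra=0$ for $b\in E_v$. It is orthogonal to $f$ and has length $|a||f|$. Fix orthonormal $a,b\in E_v$. Then $J_a,J_b$ are anticommuting orthogonal complex structures on $F_v$. For unit $f$, \eqref{eq:z} gives $J_af,J_bf\in E_f$ and $J_aJ_bf\in L_{J_bf}=L_f$.

Fix $c\in E_v$ and define $S:F_v\to F_v$ by $Sx=D_x(v)c$. By Step 2, the operators $S$, $SJ_a$, $SJ_b$ and $SJ_aJ_b$ are skew. Hence $S$ anticommutes with each of the skew operators $J_a$, $J_b$ and $J_aJ_b$. The first two relations imply that $S$ also commutes with $J_aJ_b$. So $S=0$.
\end{proof}

\begin{theorem}\label{thm:proj}
Let $g$ be pointwise $\delta$-pinched with $\delta>2/11$. If $N$ has an even invariant orthogonal projector $P$ of rank $1\leq r<n/2$, then the restricted holonomy group is not $\SO(n)$.
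\end{theorem}
\begin{proof}
By \eqref{eq:theta}, $\theta<3$. Suppose first that $r=1$. Since $\pi_1(SM)=\pi_1(M)$, the image of $P$ has a unit section $u$ over a cover of $M$ of degree at most $2$. It is invariant, and either even or odd. On each fibre, $u$ is a self-map of the sphere homotopic to the identity, whereas even maps have even degree. So $u$ is odd, and the cover is K\"ahler by Proposition~\ref{prop:vector}.

Let $r\geq2$. By Propositions~\ref{prop:degree} and~\ref{prop:parity}, $P$ is the restriction of a quadratic field $Q$. As $2/11>4/25$, Lemma~\ref{lem:pinch} applies at any given point after a constant rescaling of $g$. Thus $Q$ is of Hopf type everywhere, and it is parallel by Lemma~\ref{lem:hopf}. It is not $\SO(n)$-invariant, since $E_v$ is a nonzero proper subspace of $v^\perp$.
\end{proof}

\section{The exceptional invariant structures}\label{sec:spin}

In this section $n=7$ or $8$. The maximum principle reduces the problem to spinors of degree at most $2$. Of these, only linear spinors in dimension $8$ survive, and we show that they are parallel.

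\subsection{Polynomial spinors}
Let $\Sigma$ be the real spinor bundle if $n=7$, and a real half-spinor bundle if $n=8$. It has rank $8$. Write $c$ for Clifford multiplication, with $c(v)^2=-|v|^2$. Let $\mathcal M_\ell\subset\Sym^\ell_0TM\otimes\Sigma$ be the bundle of \emph{monogenic} polynomials of degree $\ell$, that is, those annihilated by $\sum c(e_i)\partial/\partial y_i$. Its highest weight is $(\ell+\frac12,\frac12,\frac12)$ if $n=7$, and $(\ell+\frac12,\frac12,\frac12,\pm\frac12)$ if $n=8$. We call a section $m$ of $\mathcal M_\ell$ a \emph{twistor section} if $\nabla m$ has no component in the Cartan summand $\mathcal M_{\ell+1}\subset T^*M\otimes\mathcal M_\ell$.

\begin{proposition}[{\cite[Lemmas~5.2, 5.3, 5.6 and Theorem~5.5]{ZZ26}}]\label{prop:spinor}
Suppose that $N$ carries the almost complex structure or the $G_2$-structure of Proposition~\ref{prop:red}. On a finite spin cover of $M$ there are a smooth unit section $s$ of $\pi^*\Sigma$, of finite degree $\ell$ and parity $(-1)^\ell$, and a smooth real function $\lambda$ on the base, zero if $n=8$, such that
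$$
 Xs=\lambda\,c(v)s.
$$
Moreover, $\mathcal M_\ell$ has a twistor section which is not identically zero.
\end{proposition}

No pinching is assumed in this statement.

\begin{lemma}\label{lem:ell}
In Proposition~\ref{prop:spinor} one has $\ell\geq1$. Moreover, $2\ell+1\leq2\theta$ if $n=7$, and $2\ell+1\leq3\theta$ if $n=8$.
\end{lemma}
\begin{proof}
If $\ell=0$, then $s$ is a unit spinor on the base with $\nabla_xs=\lambda c(x)s$. The integrated Lichnerowicz formula gives $\frac14\int\scal_g=(n^2-n)\int\lambda^2\geq0$, which is impossible.

Regard the twistor section $m$ as an equivariant function on the spin frame bundle. Let $\mu$ be a highest weight vector of the dual representation, and put $\phi=\mu(m)$. This is a highest weight function, nonzero by irreducibility. Since $\zeta\otimes\mu$ lies in the Cartan summand, $X_\zeta\phi=(\zeta\otimes\mu)(\nabla m)=0$. Now apply Theorem~\ref{thm:max}.
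\end{proof}

\subsection{Two vanishing results}
For a representation $\rho$ of $\so(V)$ and an orthonormal basis $(\xi_i)$ of $\Lambda^2V$, consider the endomorphism $-\sum_i\rho(A\xi_i)\rho(\xi_i)$. Let $\mathcal Q$ be this endomorphism for $\mathcal M_\ell$. Let $\mathcal K$ be the compression to $\mathcal M_\ell$ of the corresponding endomorphism of the factor $\Sym_0^\ell V$. Let $\mathcal R$ be the compression of $-\Ric_g$ acting as a derivation on the $\ell$ tensor indices. Put $\mathcal S=-\scal_g\Id$ and
$$
 \mathcal C=\mathcal Q-\mathcal K-\tfrac18\mathcal S,\qquad
 \mathcal W_t=\mathcal C+(1+t)\mathcal K+\tfrac{1-t}8\mathcal S.
$$
Thus $\mathcal C$ is the mixed tensor--spinor term of $\mathcal Q$. Part (i) below is the lower bound for the operator $I_c$ of \cite[Lemma~5.8]{ZZ26}, written out by means of the identities in that lemma. Part (ii) is contained in \cite[Lemma~5.9]{ZZ26}.

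\begin{lemma}[Zhang--Zhang]\label{lem:ZZ}
Let $\ell\geq1$, $\nu=n+2\ell$, $d=n+\ell-1$ and $L=(\ell-1)(\ell+n)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\delta\leq K\leq1$ at a point, then for every $b\geq0$,
\begin{multline*}
 \bigl(b(\nu+4)+4d\bigr)\mathcal K+6(b+d)\mathcal C-2L\mathcal R+(b+d-L-\nu)\mathcal S\\
 \geq\nu d\bigl[(\delta b-n+1)(\ell+1)+(1+\delta)d\bigr].
\end{multline*}
\item Every twistor section satisfies $\int_M\la\mathcal W_tm,m\ra\leq0$ for $0\leq t\leq1$.
\end{enumerate}
\end{lemma}

We use the same linear combinations as \cite{ZZ26}, keeping track of $\delta$.

\begin{lemma}\label{lem:vanish}
Let $g$ be pointwise $\delta$-pinched with $\delta>2/9$. If $(n,\ell)=(7,1)$ or $(8,2)$, then every twistor section of $\mathcal M_\ell$ is zero.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ZZ}(ii), it suffices to find a constant $t\in[0,1]$ for which $\mathcal W_t$ is positive definite at every point. As $\mathcal W_t$ is linear in the curvature, we may assume that $\delta\leq K\leq1$ at the point considered.

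For $(n,\ell)=(7,1)$, take $b=8$. This gives $90\,\mathcal W_{7/15}\geq63(23\delta-5)>0$.

Let $n=8$. On $\mathcal M_1$ we have $\mathcal K=\mathcal R$, and $b=8$ gives $\mathcal C+\frac32\mathcal R+\frac1{16}\mathcal S\geq5(4\delta-1)$. Fixing one tensor index of an element of $\mathcal M_2$ produces an element of $\mathcal M_1$, and both $\mathcal C$ and $\mathcal R$ are sums over the tensor indices. Hence
$$
 \mathcal C+\tfrac32\mathcal R+\tfrac18\mathcal S\geq10(4\delta-1)\qquad\text{on }\mathcal M_2.
$$
For $\ell=2$ and $b=142/9$, Lemma~\ref{lem:ZZ}(i) reads
$$
 \tfrac{2596}9\mathcal K+\tfrac{446}3\mathcal C-20\mathcal R+\tfrac{25}9\mathcal S\geq6084\delta-1296.
$$
Adding $40/3$ times the previous inequality, we obtain
$$
 162\,\mathcal W_{569/729}\geq\tfrac13(19852\delta-4288)>\tfrac{1112}{27}.\qedhere
$$
\end{proof}

\subsection{Linear spinors and triality}
The case $(n,\ell)=(8,1)$ occurs on the quaternionic hyperbolic plane, so no vanishing theorem can remove it. Here $s(v)=\psi v$ for an isometry $\psi:TM\to\Sigma$. Geometries defined by such isometries were studied by Witt \cite{Witt08}. The following result uses only the sign of the curvature.

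\begin{theorem}\label{thm:triality}
On a spin $8$-manifold of negative sectional curvature, every smooth bundle isometry $\psi:TM\to\Sigma$ with $(\nabla_v\psi)v=0$ for all $v$ is parallel.
\end{theorem}
\begin{proof}
Fix a tangent space $V$. Let $\rho$ be the representation of $\so(V)$ on $\Sigma$, and let $W$ be the other half-spin representation. Put
$$
 T_x=\psi^{-1}\nabla_x\psi,\qquad\tau(\xi)=\psi^{-1}\rho(\xi)\psi.
$$
Then $\la T_xy,z\ra$ is a $3$-form, which we also view as the map $T(x\wedge y)=T_xy$. We must show that $T=0$. The map $\tau$ is an automorphism of $\so(V)$, hence orthogonal. Composition with $\tau$ turns the representation $V$ into $\Sigma$. So $\tau$ is outer, and it either fixes the class of $W$ or permutes the classes of $V,\Sigma,W$ cyclically.

\smallskip
\noindent\emph{Step 1: a curvature identity.}
Let $v,w$ be orthonormal. Since $\psi$ is an isometry, $\la(\nabla^2_{v,v}\psi)w,\psi w\ra=-|T_vw|^2$. As in Lemma~\ref{lem:gray}, with $R=R(v,w)$,
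$$
 (\nabla^2_{v,v}\psi)w=-(R\cdot\psi)v=\psi Rv-\rho(R)\psi v.
$$
Thus the quadratic form $\la(1-\tau)A\xi,\xi\ra+|T\xi|^2$ vanishes on decomposable $\xi$. It is therefore a combination of the Pl\"ucker quadrics: for some linear form $\omega$ on $\Lambda^4V$,
\begin{equation}\label{eq:plucker}
 \la(1-\tau)A\xi,\xi\ra+|T\xi|^2=\omega(\xi\wedge\xi)\qquad(\xi\in\Lambda^2V).
\end{equation}
For a subspace $\mathfrak e\subset\Lambda^2V$ with orthonormal basis $(\xi_i)$, write $A[\mathfrak e]=\sum A[\xi_i]$. Suppose that $\mathfrak e$ is a plane which $\tau$ rotates through an angle $\beta$, or a line on which $\tau=\cos\beta=\pm1$. Then \eqref{eq:plucker} gives
\begin{equation}\label{eq:rot}
 (1-\cos\beta)A[\mathfrak e]\leq\sum_i\omega(\xi_i\wedge\xi_i).
\end{equation}

\smallskip
\noindent\emph{Step 2: the case where $\tau$ fixes $W$.}
Identify $\so(V)$ isometrically with $\so(W)=\Lambda^2W$. By triality, $V$ and $\Sigma$ become the half-spin representations of $\so(W)$. Also $\tau=\Lambda^2\gamma$ for an orthogonal map $\gamma$ of $W$ with determinant $-1$. Let $(f_i)$ be any orthonormal basis of $W$. We need three facts.
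\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item $\sum_{j=1}^4A[f_{2j-1}\wedge f_{2j}]>0$. Indeed, these four elements span a Cartan subalgebra, which also has an orthonormal basis of decomposable elements of $\Lambda^2V$.
\item $\sum_{j\geq2}A[f_1\wedge f_j]=\frac14\tr A>0$. Indeed, the left side is a quadratic form in $f_1$ depending equivariantly on $A$. Its trace-free part is zero, because the scalar, Ricci and Weyl summands of the curvature tensors on $V$ are not isomorphic to $\Sym^2_0W$.
\item $\omega(\xi\wedge\xi)=h(f_1)+h(f_2)$ for $\xi=f_1\wedge f_2$, where $h$ is a fixed trace-free quadratic form on $W$. Indeed, let $\Pi$ be the projector onto the span of $f_1,f_2$. Then $\xi$ acts with square $-\Pi$ on $W$ and $-\frac14$ on $\Sigma$. This action is $\frac12c(\xi)$, so $c(\xi\wedge\xi)=c(\xi)^2+1$ equals $1-4\Pi$ on $W$ and $0$ on $\Sigma$. As $c$ is injective on $\Lambda^4V$, the number $\omega(\xi\wedge\xi)$ is a linear function of $\Pi-\frac14$.
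\end{enumerate}

Let $W_\pm$ be the $\pm1$-eigenspaces of $\gamma$; both have odd dimension. Choose arbitrary unit vectors $f_\pm\in W_\pm$. Split their orthogonal complement into orthogonal planes $U_1,U_2,U_3$ which $\gamma$ rotates through angles $\beta_1,\beta_2,\beta_3$. Put $h_\pm=h(f_\pm)$ and $h_j=\tr(h|_{U_j})$. By (3) and \eqref{eq:rot}, applied to $\Lambda^2U_j$, to $\R f_+\wedge f_-$ and to $f_\pm\wedge U_j$,
\begin{equation}\label{eq:caseI}
\begin{gathered}
 h_j\geq0,\qquad2A[f_+\wedge f_-]\leq h_++h_-=-(h_1+h_2+h_3)\leq0,\\
 (1\mp\cos\beta_j)A[f_\pm\wedge U_j]\leq2h_\pm+h_j.
\end{gathered}
\end{equation}
By (2), there are then indices $j,k$ with $A[f_+\wedge U_j]>0$ and $A[f_-\wedge U_k]>0$. The two corresponding inequalities in the last line of \eqref{eq:caseI} have nonnegative left sides. Their right sides add up to $h_j+h_k-2(h_1+h_2+h_3)\leq0$. So all four sides vanish. It follows that $\beta_j=0$ and $\beta_k=\pi$. Hence $j\neq k$, and $h_1=h_2=h_3=h_\pm=0$. Since $f_\pm$ were arbitrary, $h$ vanishes on $W_+$ and on $W_-$.

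Suppose that the third angle is not a multiple of $\pi$, and let $(p,p')$ be an orthonormal basis of the third plane $U=(W_+\oplus W_-)^\perp$. By \eqref{eq:caseI}, $A[f_+\wedge f_-]\leq0$ and $A[f_\pm\wedge U]\leq0$ for all unit $f_\pm\in W_\pm$. For orthonormal bases $(f_\pm^i)_{i=1}^3$ of $W_\pm$, (1) gives
$$
 A[f_+^1\wedge f_-^1]+A[f_+^2\wedge f_-^2]+A[f_+^3\wedge p]+A[f_-^3\wedge p']>0.
$$
Adding the same inequality with $p,p'$ interchanged yields a contradiction.

Thus $W_+$ and $W_-$ have dimensions $3$ and $5$ in some order. By \eqref{eq:plucker} and (3), $T$ vanishes on $\so(W_+)\oplus\so(W_-)\simeq\mathfrak{sp}(1)\oplus\mathfrak{sp}(2)$. Under this algebra $V\otimes\C=\C^2\otimes\C^4$, and the two ideals complexify to $\Sym^2\C^2\otimes\varepsilon$ and $\Lambda^2\C^2\otimes\Sym^2\C^4$, where $\varepsilon$ is the symplectic form of $\C^4$. Vanishing on the second ideal makes the $3$-form $T$ symmetric in its $\C^2$-indices, so $T\in\Sym^3\C^2\otimes\Lambda^3\C^4$. Vanishing on the first says that its contraction with $\varepsilon$ is zero. This contraction $\Lambda^3\C^4\to\C^4$ is an isomorphism, so $T=0$.

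\smallskip
\noindent\emph{Step 3: a normal form in the cyclic case.}
The outer class of $\tau$ now contains an automorphism $\tau_0$ of order $3$ with fixed algebra $\mathfrak g_2$. Every automorphism in this class is conjugate, by an inner automorphism, to $\tau_0\circ\operatorname{Ad}(\gamma)$ with $\gamma$ in a maximal torus of $G_2$ \cite{deS56}. We may therefore assume that
$$
 V=\R^2\oplus\C^3,\qquad\tau=\tau_0\circ\operatorname{Ad}(\gamma),\qquad
 \gamma=\operatorname{diag}(e^{i\beta_1},e^{i\beta_2},e^{i\beta_3})\in\SU(3)\subset G_2.
$$
Let $x_j,y_j$ be the standard real basis of $\C^3$, let $\sigma_0$ be the unit bivector of $\R^2$, and put $\sigma_j=x_j\wedge y_j$ and $\sigma=\sigma_1+\sigma_2+\sigma_3$. Let $e_0\in\R^2$ be a unit vector fixed by $G_2$, and let $e_1,e_2$ be its rotations through $\pm2\pi/3$. For $x\in\C^3$ and $k=0,1,2$, put
$$
 \xi_k(x)=2e_k\wedge x+\iota_x\varrho,\qquad\varrho=\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3).
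$$
For a suitable choice of the phase of the coordinates, the standard description of $\mathfrak g_2$ is $\su(3)\oplus\xi_0(\C^3)$.

The centralizer $\mathfrak z$ of $\su(3)$ is spanned by $\sigma_0$ and $\sigma$. It meets $\mathfrak g_2$ trivially, so $\tau_0$ and $\tau$ rotate it through $\pm2\pi/3$. The standard representation of $\su(3)$ has multiplicity $3$ in $\so(V)\otimes\C$. Its multiplicity space is the sum of three distinct weight lines for $\mathfrak z$, which $\tau_0$ permutes cyclically. The rotation of $\R^2$ through $2\pi/3$ acts on these lines by the three cube roots of unity. This rotation and its inverse therefore carry the fixed line of $\tau_0$ to its two other eigenlines. After interchanging $e_1,e_2$ if necessary, we obtain
\begin{equation}\label{eq:tauxi}
 \tau\,\xi_k(x)=\xi_k\bigl(e^{2\pi ik/3}\gamma x\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 4: the cyclic case does not occur.}
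For $\{j,l,m\}=\{1,2,3\}$, put
$$
 w_j=\omega(\sigma_l\wedge\sigma_m),\qquad p_k=\omega(e_k\wedge\varrho),\qquad
 a_{jk}=A[\xi_k(x_j)]+A[\xi_k(y_j)].
$$
Note that $p_0+p_1+p_2=0$. Since $\tau$ fixes $\sigma_l-\sigma_m$, \eqref{eq:rot} gives $w_j\leq0$. Applied to $\mathfrak z$, it gives $\frac32A[\mathfrak z]\leq\frac23\sum w_j\leq0$. As $A[\sigma_0]>0$, it follows that $A[\sigma]<0$.

We have $\iota_{x_1}\varrho=x_2\wedge x_3-y_2\wedge y_3$ and $\iota_{y_1}\varrho=-x_2\wedge y_3-y_2\wedge x_3$, and cyclically. Hence
$$
 \xi_k(x_j)\wedge\xi_k(x_j)+\xi_k(y_j)\wedge\xi_k(y_j)=4e_k\wedge\varrho+4\sigma_l\wedge\sigma_m.
$$
By \eqref{eq:rot} and \eqref{eq:tauxi},
\begin{equation}\label{eq:caseII}
 \bigl(1-\cos(\beta_j+2\pi k/3)\bigr)a_{jk}\leq4p_k+4w_j\leq4p_k.
\end{equation}
By \eqref{eq:bianchi}, $A[\iota_{x_j}\varrho]+A[\iota_{y_j}\varrho]+2\la A\sigma_l,\sigma_m\ra$ is the sum of the four values $K(x,x')$ with $x\in\{x_l,y_l\}$ and $x'\in\{x_m,y_m\}$. Let now $x,x'$ run through the real basis of $\C^3$. The Bianchi identity also gives $\sum_x\la A(e_k\wedge x),\iota_x\varrho\ra=0$. Altogether,
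$$
 \sum_ja_{jk}+A[\sigma]=4\sum_xK(e_k,x)+\sum_{\{x,x'\}}K(x,x')>0.
$$
So for every $k$ there is an index $j(k)$ with $a_{j(k)k}>0$. By \eqref{eq:caseII}, all $p_k$ are nonnegative, hence zero, and $\beta_{j(k)}\equiv-2\pi k/3$ modulo $2\pi$.

The eigenvalues of $\gamma$ are thus the three cube roots of unity. Then $\tau^3=1$, and by \eqref{eq:tauxi} the fixed algebra of $\tau$ has dimension $2+6=8$. By the classification of automorphisms of order $3$ \cite{WG68}, it is $\su(3)$ acting on $V$ by the adjoint representation. Its orthogonal complement $\mathfrak m$ is an irreducible real module of dimension $20$, and it contains $\sigma_0$. So $A[\mathfrak m]$ is $20$ times the mean of $K$ over the orbit of $\sigma_0$, and is positive. On the other hand, the symmetric part of $\tau$ on $\mathfrak m$ is $-\frac12$. Summing \eqref{eq:plucker} over an orthonormal basis of decomposable elements gives
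$$
 \tfrac32A[\mathfrak m]=\tr\bigl((1-\tau)A\bigr)\leq0.
$$
This contradiction completes the proof.
\end{proof}

\begin{corollary}\label{cor:spin}
Let $g$ be pointwise $\delta$-pinched with $\delta>2/9$. If $n=7$, the almost complex structure of Proposition~\ref{prop:red} does not exist. If $n=8$ and the $G_2$-structure exists, then the restricted holonomy group is not $\SO(8)$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:spinor}. Since $\theta<7/3$, Lemma~\ref{lem:ell} leaves only $(n,\ell)=(7,1)$, $(8,1)$ and $(8,2)$. Lemma~\ref{lem:vanish} excludes the first and the last. In the remaining case $s(v)=\psi v$, with $\psi$ as in Theorem~\ref{thm:triality}. So $\psi$ is parallel, and $V\simeq\Sigma$ as representations of the holonomy algebra. This algebra cannot be $\so(8)$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first recall the implications which hold for every negatively curved metric. The restricted holonomy group has countable index in the holonomy group, so (c) holds if and only if the restricted group is $\SO(n)$. This condition is unchanged by finite covers.

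The universal cover is irreducible, is not Ricci-flat, and is not a symmetric space of higher rank. The Berger--Simons classification \cite[Chapter~10]{Besse} therefore gives (c)$\Leftrightarrow$(d). If (d) fails, the holonomy group lies in the normalizer of the restricted group, a proper closed subgroup $G\subset\SO(n)$. The corresponding parallel reduction defines a submersion $FM\to G\backslash\SO(n)$ which is constant along the flow. Hence (a)$\Rightarrow$(d).

Finally, (b)$\Rightarrow$(a) is trivial. Conversely, since $\SO(n-1)$ is semisimple, an ergodic frame flow is mixing \cite{Lef23}. The geodesic flow is Bernoulli \cite{OW73,Rat74}, and a weakly mixing compact group extension of a Bernoulli automorphism is Bernoulli \cite{Rud78}. Applying this to the time-$t$ maps gives (a)$\Rightarrow$(b).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only (c)$\Rightarrow$(a) remains. Suppose that the frame flow is not ergodic, and pass to the cover given by Proposition~\ref{prop:red}. We have $\theta<3$ by \eqref{eq:theta}. A unit section is covered by Proposition~\ref{prop:vector}, a projector by Theorem~\ref{thm:proj}, and the two exceptional structures by Corollary~\ref{cor:spin}. In every case that can occur, the restricted holonomy group is not $\SO(n)$.
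\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quarter}]
Since $1/4>2/9$, Theorem~\ref{thm:main} applies. If the flow is not Bernoulli, the universal cover is a Cayley hyperbolic plane, K\"ahler, or quaternion-K\"ahler with $n\geq8$. In the last two cases, let $(J_\alpha)$ be the complex structure or a local quaternionic triple. Then $Q(y)=\sum J_\alpha y\otimes J_\alpha y$ is a parallel solution of \eqref{eq:Q}, of rank $1$ or $3$.

Lemma~\ref{lem:pinch}(i), whose proof is local, gives $K(v,a)=\kappa(x)$ for all unit $v\in T_xM$ and $a\in E_v$. Thus the holomorphic, respectively quaternionic, sectional curvature is constant at each point. By the Schur lemmas for these geometries (\cite[Chapter~IX, Section~7]{KN69} and \cite{Ish74}), the universal cover is a complex or quaternionic hyperbolic space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Let $\theta<1$. Proposition~\ref{prop:degree}(ii) excludes the unit sections and projectors of Proposition~\ref{prop:red}. The exceptional structures are excluded by Lemma~\ref{lem:ell}, which would give $3\leq2\ell+1\leq3\theta$. So the flow is ergodic, hence Bernoulli. Part (ii) follows from Propositions~\ref{prop:red}(i) and~\ref{prop:vector}.
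\end{proof}

To see that (i) is sharp, consider a complex hyperbolic metric of holomorphic curvature $-4$, and put $t=\la Je_1,e_2\ra$. Then $K(e_1,e_2)=1+3t^2$. The singular values of the compression of $R(e_1,e_2)$ to $\{e_1,e_2\}^\perp$ are $|1-3t^2|$ and, if $n\geq6$, also $2|t|$. Hence $\theta=1$, while the frame flow is not ergodic.

\end{document}
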